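# Vanishing cycles and the ranks in a one-parameter family of elliptic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the specializations, ordered by height, of a one-parameter family of elliptic curves over $\mathbf F_q(t)$ whose singular fibres are separable and include a multiplicative one. For fixed $q$, all but a proportion $O(1/\log q)$ of them have the generic analytic rank or that rank plus one. The one-level density conjecture holds for Fourier support of length proportional to $\log q$. This proves the analytic form of Silverman's density conjecture for these families when first the height and then $q$ tend to infinity. The main step is a vanishing theorem for the cohomology of the space of quasi-maps.

---

Let $E$ be a non-isotrivial elliptic curve of rank $r$ over $K(\lambda)$, where $K$ is a global field. All but finitely many specializations $E_f$, for $f\in\mathbf P^1(K)$, have rank at least $r$ [Si1]. Silverman's density conjecture, formulated over $\mathbf Q$ in [Si2], predicts that almost all of them have rank $r$ or $r+1$.

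We take $K=\mathbf F_q(t)$ of characteristic $p\ge5$, and assume throughout:

- **(M)** $E$ has multiplicative reduction at some place of $K(\lambda)/K$.
- **(S)** The places of $K(\lambda)/K$ where $E$ has bad reduction have residue fields separable over $K$.

Let $d$ bound the degree of the family, in the sense of Section 1.1. Condition (S) is automatic if $p>12d$. Without hypotheses of this kind the root number can be biased [CCH].

Let $\rho$ be the generic analytic rank in the sense of Nagao (Definition 1.1), and let $\langle\ \rangle_N$ denote the mean over $f$ of height at most $N$. We prove

$$\limsup_{N\to\infty}\Bigl|\langle r_{\rm an}(E_f)\rangle_N-\rho-\tfrac12\Bigr|\le\frac{c_d}{\log q},\tag{4.4}$$

$$\liminf_{N\to\infty}\bigl\langle \mathbf 1_{r_{\rm an}(E_f)=\rho+i}\bigr\rangle_N\ge\frac12-\frac{c_d}{\log q}\qquad(i=0,1),\tag{4.5}$$

where $c_d$ depends only on $d$. We deduce that the Mordell–Weil rank is $r$ or $r+1$ outside a proportion $c_d/\log q$ in two cases. The first is that $E$ is defined over $\mathbf F_q(\lambda)$. The second is that $r=\rho$, which is predicted by the Tate conjecture and holds for rational elliptic surfaces. These statements form Theorem 4.5. We do not obtain density exactly one for a fixed $q$.

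Over $\mathbf Q$, Fouvry–Pomykała [FP], Michel [Mic] and Silverman [Si3] bounded the average rank under standard conjectures, and Miller [Mil] computed the one-level density for small support. The rank bounds grow with the degree of the conductor of the family. The same method over $\mathbf F_q(t)$ is Lemma 4.1 below, and it has the same limitation. For the present state of the conjecture, and for results on families of twists, see [KPS] and [Bo].

For fixed $q$, the explicit formula has been applied to all elliptic curves [Br], [Ba] and to twists [CL], [MS]. Katz [Ka] treats many families with $q\to\infty$ first. With our order of limits, Ellenberg–Landesman [EL] prove the minimalist conjecture for quadratic twists. Wang [Wa] obtains arbitrarily large support for quadratic Dirichlet $L$-functions when $q$ is large, using [BDPW] and [MPPR]. In these last two results the points of bad reduction move freely, so braid groups are available. In a general one-parameter family they fill a subvariety of large codimension in the configuration space. To my knowledge, no bound for the excess average rank tending to $\frac12$ was known for such families in this order of limits.

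We work on the projective space of pairs of binary forms of degree $N$. Near a pair with many common zeros, the vanishing cycles at the different zeros depend on independent coordinates (Proposition 2.2). Each zero of suitable multiplicity lowers the top degree of a certain local cohomology by one (Proposition 2.5). A Lefschetz argument turns this into global vanishing in a range linear in $N$ (Theorem 3.2). Taking traces, we find that the mean of the $m$-th power sum of the zeros hardly changes from $N-1$ to $N$. We can therefore increase $N$ to $2m$, where this mean is elementary.

The principle of combining stability with exponential bounds for Betti numbers is used in [BDPW] and [Wa]. Vanishing cycles are applied to short sums of trace functions in [SS]. The computation of monodromy by moments is due to Katz and Larsen [Ka]. We use nearby cycles over general bases as developed in [Or] and [Sa].

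Section 1 introduces the sheaves. Section 2 contains the local study and Section 3 the global one. The arithmetic statements are deduced in Section 4.

We write $\Lambda=\overline{\mathbf Q}_2$ and identify it with $\mathbf C$. Cohomology is geometric, $F$ is the geometric Frobenius, and weights are estimated by [De]. Statements about $\Lambda$-sheaves on strict localizations are obtained from those modulo $2^n$ by passing to the limit. Constants in $O_d$ depend only on $d$. Those in $O$ and $\ll$ may depend on $E$ and $q$.

## 1. Sheaves on the space of quasi-maps

### 1.1. The family

Let $C=\mathbf P^1$ have coordinate $t$, and put $Y=C\times\mathbf P^1_\lambda$. Write $E$ as $y^2=x^3+Ax+B$, where $A,B$ are forms on $Y$ of bidegrees $(4d_1,4d_2)$ and $(6d_1,6d_2)$, and the equation is minimal along every curve. We assume $d_1,d_2\le d$. Let $\Delta=4A^3+27B^2$, and let $\delta$ be the reduced equation of the curve $D=\{\Delta=0\}$. Then $\Delta$ divides $\delta^{12d}$.

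For any family $\pi$ of affine Weierstrass cubics, the involution $y\mapsto-y$ gives a splitting

$$R\pi_!\Lambda=R^1\pi_!\Lambda[-1]\oplus\Lambda(-1)[-2].\tag{1.1}$$

The sheaf $R^1\pi_!\Lambda$ has weights $\le1$ and injective cospecialization maps. Its rank is $2,1,0$ at smooth, nodal and cuspidal cubics respectively. Let $\mathcal E$ be this sheaf on $Y$. It is tame along $D$ because $p\ge5$.

Let $\Xi\subset D$ consist of the singular points of $D$ and the zeros of $A$ on the multiplicative components. On $D\setminus\Xi$, the sheaf $\mathcal E$ is lisse and its stalks are the inertia invariants. Let $\Sigma\subset C$ be the image of $\Xi$ together with that of the locus where $D\to C$ is not étale. By (S) and Bézout's theorem, $\Sigma$ has $O_d(1)$ geometric points.

Let $(c',c)$ be the bidegree of the conductor divisor, in which additive components count twice. For $z\notin\Sigma$, the restriction $\mathcal L_z$ of $\mathcal E$ to $z\times\mathbf P^1$ is a middle extension. By (M) it has a multiplicative point, so the $j$-invariant is non-constant and $\mathcal L_z$ is geometrically irreducible. The Grothendieck–Ogg–Shafarevich formula gives $\dim H^1(\mathbf P^1,\mathcal L_z)=c-4$. Thus $4\le c\le12d$, and $\delta$ has degree at least $2$ in $\lambda$.

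**Definition 1.1.** Let $\gamma_i$ be the eigenvalues of $q^{-2}F$ on $H^3(Y,\mathcal E)$; they satisfy $|\gamma_i|\le1$. The *generic analytic rank* $\rho$ is the number of $\gamma_i$ equal to $1$.

Equivalently, $\rho$ is the Cesàro limit of $-q^{-2m}\sum_{Y(\mathbf F_{q^m})}\operatorname{Tr}(F^m,\mathcal E)$. This is Nagao's sum, as in [RS].

**Lemma 1.2.** *If $d_2=1$, then $\rho=r$.*

*Proof.* For the projection $Y\to C$, the sheaf $R^2$ is punctual of weights $\le3$, and $R^1$ is generically pure of weight $2$. Hence $H^3(Y,\mathcal E)(2)$ is the space of geometric coinvariants of $H^1(\mathbf P^1_{\bar K},\mathcal E)(1)$. For a rational elliptic surface the latter is $E(\bar K(\lambda))\otimes\Lambda$, on which the Galois group of $K$ acts through a finite quotient. Its invariants have dimension $r$. ∎

### 1.2. Quasi-maps and critical points

Let $V_N$ be the space of non-zero pairs $f=(g,h)$ of forms of degree $N$ on $C$, and let $P_N=V_N/\mathbf G_m=\mathbf P^{2N+1}$. A common zero of $g$ and $h$ is called a *base point*. Every $f\in P_N$ is uniquely $Gf_1$, with $G$ an effective divisor and $f_1$ a morphism $C\to\mathbf P^1$. Let $P_N^\circ$ and $V_N^\circ$ be the open subsets where $\deg f_1>12d$. Their complements have codimension $N-12d$.

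Substituting $f$ in the equation gives a Weierstrass cubic on $C\times P_N$. We denote its sheaf again by $\mathcal E$, and the restriction to $C\times f$ by $\mathcal E_f$. The stalk at a base point is zero.

If $f\in P_N^\circ$, the graph of $f_1$ lies in no curve of bidegree $(12d_1,12d_2)$. So $\Delta(f)\ne0$ and the $j$-invariant is non-constant. It follows that $H^i(C,\mathcal E_f)=0$ for $i\neq1$. Put

$$\mathcal H=R^1{\rm pr}_{2*}\mathcal E\quad\text{on }P_N^\circ,$$

and extend it by zero to $P_N$. It has weights $\le2$. For $f\in P_N^\circ$ and any effective divisor $G$, excision gives

$$0\to\bigoplus_{z\in\operatorname{supp}G}\mathcal E_{f,z}\to\mathcal H_{Gf}\to\mathcal H_f\to0.\tag{1.2}$$

**Definition 1.3.** A point $z\in C$ is *critical* for $f\in P_N^\circ$ if $\delta(f)$ has a multiple zero at $z$, or if $f(z)\neq0$ and $(z,f(z))\in\Xi$. We call $f$ *regular* if it has no critical point.

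Base points are critical. The critical pairs $(z,f)$ form a closed subset $Z\subset C\times P_N^\circ$, finite over $P_N^\circ$.

**Lemma 1.4.** *Let $N>12d$.*

1. *In the space of jets of pairs modulo $(t-z)^m$, the condition $\operatorname{ord}_z\delta(f)\ge m$ has codimension at least $(m-1)/12d$. If $z\notin\Sigma$ and $m\ge2$, its codimension is also at least $2$. A general $f$ is regular.*
2. *Outside $Z$, the projection $C\times P_N^\circ\to P_N^\circ$ is universally locally acyclic relative to $\mathcal E$. For regular $f$, the sheaf $\mathcal E_f$ is a middle extension and $\mathcal H_f$ has dimension $b_N=cN+c'-4$.*
3. *The cospecialization maps of $\mathcal H$ on $P_N^\circ$ are injective.*

*Proof.* 1. Remove from $\delta$ the factor $t-z$, if it occurs. After a linear change of $(g,h)$, what remains is a unit times a polynomial monic in $g$, of degree at most $12d$. For fixed $h$, the condition forces $g$ to agree with one of its finitely many roots to order $(m-1)/12d$. This gives the first bound.

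If $z\notin\Sigma$, a multiple zero means either that $f(z)=0$, or that the graph meets $D$ over $z$ and is tangent to it. Both conditions have codimension $2$. Letting $z$ vary gives the last assertion.

2. Outside $Z$, the divisor $\delta(f)=0$ is étale over $P_N^\circ$. The sheaf is lisse on this divisor and on its complement, and is tame along it. This implies universal local acyclicity. The other assertions follow from Abhyankar's lemma and the Grothendieck–Ogg–Shafarevich formula.

3. We argue as in [Ka, 9.1.3]. Locally, on an open $U\subset V_N^\circ$, choose $t_0$ with $\Delta(f)(t_0)\neq0$. Define $\mathcal H'$ like $\mathcal H$, using compact supports on $C\setminus t_0$. It surjects onto $\mathcal H$ with lisse kernel, so it suffices to treat $\mathcal H'$.

The affine cubic over $(C\setminus t_0)\times U$ is a hypersurface, so its shifted constant sheaf is perverse. It is affine over $U$. By Artin's theorem and (1.1), $\mathcal H'[\dim U]$ lies in ${}^pD^{\ge0}$. Hence $\mathcal H'$ has no non-zero subsheaf with nowhere dense support. ∎

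### 1.3. The complement of the resultant

Let $j$ be the inclusion in $P_N$ of the locus without base points, and put $\mathcal J=Rj_*\Lambda$. Let ${\rm Conf}_k$ be the space of reduced divisors of degree $k$ on $C$, with its sign local system ${\rm sgn}$. Let $\nu_k\colon{\rm Conf}_k\times P_{N-k}\to P_N$ be multiplication.

**Lemma 1.5.** *We have $R^kj_*\Lambda=\nu_{k!}{\rm sgn}(-k)$. The trace of $F$ on $\mathcal J$ at $f=Gf_1\in P_N(\mathbf F_q)$ is*

$$\omega(f)=\prod_{P\mid G}(1-q^{\deg P}),$$

*where $P$ runs over closed points.*

*Proof.* Put $\mathcal S^k=\nu_{k!}{\rm sgn}=\wedge^k(\nu_{1*}\Lambda)$. The complex $\mathcal S^0\to\mathcal S^1\to\cdots$ resolves $j_!\Lambda$, because its stalk is the augmented cochain complex of the simplex on the set of base points.

The sheaf $\mathcal S^k$ is also the sign part of the direct image of $\Lambda$ under the finite map $C^k\times P_{N-k}\to P_N$. The source is smooth of dimension $\dim P_N-k$. Duality therefore gives $R\mathcal Hom(\mathcal S^k[-k],\Lambda)=\mathcal S^k(-k)[-k]$. Since $\mathcal J=R\mathcal Hom(j_!\Lambda,\Lambda)$, the first assertion follows. The trace is then $\det(1-qF)$ on the permutation representation of the base points. ∎

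## 2. Vanishing cycles

In this section we work over $\overline{\mathbf F}_q$, and we pull back $\mathcal H$ and $\mathcal J$ to $V_N$. We put

$$T_{a,b}(\mathcal G)=\operatorname{Sym}^a\mathcal G\otimes\wedge^b\mathcal G,\qquad e=24d.$$

### 2.1. Separation of the critical points

Let $f$ be a geometric point of $V_N^\circ$ and $S$ the strict localization at $f$. For a critical point $z$ of $f$, let $\pi_z\colon X_z\to S$ be the strict localization of $C\times S$ at $z$. Put $\Phi_z=R^1\pi_{z*}\mathcal E$.

We use the following theorem on nearby cycles over general bases: [Or, Proposition 6.1] and [Sa, Proposition 1.8, Corollary 1.9]. Suppose that a constructible complex is universally locally acyclic outside a closed subset $Z$ quasi-finite over the base. Then its nearby cycles are constructible and commute with every base change, and its vanishing cycles are supported on $Z$. Moreover, the direct images under $\pi_z$ are locally constant outside the image of $Z\cap X_z$.

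**Proposition 2.1.** *There is an exact sequence of sheaves on $S$*

$$0\to\mathcal H_f\to\mathcal H|_S\to\bigoplus_{z\ \rm critical}\Phi_z\to0,\tag{2.1}$$

*whose first term is constant. The formation of $\Phi_z$ commutes with base change. It is locally constant on the set of points having no critical point that specializes to $z$.*

*Proof.* The theorem applies by Lemma 1.4.2. By proper base change, the cone of $R\Gamma(C,\mathcal E_f)\to R{\rm pr}_{2*}\mathcal E|_S$ is the sum over critical $z$ of the cones of $\mathcal E_{f,z}\to R\pi_{z*}\mathcal E$. The first two complexes lie in degree $1$, and the map between them is injective by Lemma 1.4.3. ∎

Let $R_z\subset S$ be the locus of points having a base point that specializes to $z$. It is a divisor or is empty. Let $\mathcal J_z$ be the derived direct image of $\Lambda$ from $S\setminus R_z$. Its zeroth cohomology sheaf is $\Lambda$. By Artin's theorem, its $k$-th cohomology sheaf is supported in codimension $\ge k$.

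**Proposition 2.2.** *Suppose that $f$ is a closed point and that*

$$3\sum_{z\ \rm critical}\operatorname{ord}_z\Delta(f)\le N+1.\tag{2.2}$$

*Then there are smooth schemes $M_z$ and an essentially smooth morphism $S\to\prod_zM_z$ such that $\Phi_z$ and $R_z$ are pulled back from the corresponding strict localization $S_z$ of $M_z$. In particular, $\mathcal J|_S=\bigotimes_z\mathcal J_z$.*

*Proof.* Choose $t$ so that $\infty$ is not critical, and put $n_z=\operatorname{ord}_z\Delta(f)$. Let $M_z$ classify a monic polynomial $Q$ of degree $n_z$ together with a pair $\varphi$ of polynomials modulo $Q^3$ such that $Q\mid\Delta(\varphi)$.

Let $\widetilde V$ classify $f'\in V_N$ together with pairwise coprime monic divisors $Q_z$ of $\Delta(f')$, of degrees $n_z$. By Hensel's lemma, $\widetilde V\to V_N$ is étale at $(f,((t-z)^{n_z})_z)$. By (2.2) and the Chinese remainder theorem, the map

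$$\widetilde V\to\prod_zM_z,\qquad(f',(Q_z))\mapsto(Q_z,\ f'\bmod Q_z^3)_z$$

is the restriction of an affine space bundle over the coprime locus. So it is smooth, and each $M_z$ is smooth at the relevant point; we shrink $M_z$ to be smooth. The locus $R_z$ is the set where $\varphi$ and $Q$ have a common zero. This gives the assertion on $R_z$, and the Künneth formula gives the one on $\mathcal J$.

Fix $z$. Choose a section $\sigma$ of $S\to S_z$, and let $\kappa$ be the composite $S\to S_z\to S$. On $X_z$ the discriminant is a unit times $Q=Q_z$. The cubic polynomial $\Psi=x^3+Ax+B$ is congruent to $\Psi_1=\kappa^*\Psi$ modulo $Q^3$.

We claim that $\Psi$ and $\Psi_1$ define isomorphic finite $X_z$-schemes. In the henselian ring $\mathcal O[x]/(\Psi)$, the derivative of $\Psi$ divides $Q$, and hence so does that of $\Psi_1$. Also $\Psi_1(x)\in(Q^3)$. Newton's lemma gives a root of $\Psi_1$ congruent to $x$ modulo $Q^2$. The resulting map $\mathcal O[x]/(\Psi_1)\to\mathcal O[x]/(\Psi)$ is an isomorphism modulo $Q$. It is therefore an isomorphism, by Nakayama's lemma.

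Let $X'$ be the strict localization of $C\times S_z$ at $z$, and let $\alpha\colon X_z\to X'$ be the projection. By the local acyclicity of smooth morphisms, $\alpha^*$ is fully faithful on derived categories modulo $2^n$. Its essential image is therefore stable under kernels and extensions.

Let $\mathcal W=R^1\pi_!\mathbf Z_2$ be the lattice in $\mathcal E$. The cubic is a double cover $u$ of the $x$-line. The cokernel of $\mathbf F_2\to u_*\mathbf F_2$ is $\mathbf F_2$ extended by zero from $\{\Psi\ne0\}$. Hence $\mathcal W/2$ is the kernel of a map $\varpi_*\mathbf F_2\to\mathbf F_2$, where $\varpi$ is the projection of the finite scheme $\{\Psi=0\}$. By the claim, $\mathcal W/2$ is in the image of $\alpha^*$. So are all $\mathcal W/2^n$, compatibly.

Restricting to the section identifies the descended sheaf with $\sigma^*\mathcal W$. Thus $\mathcal E\simeq\kappa^*\mathcal E$ on $X_z$. Base change now gives $\Phi_z\simeq\kappa^*\Phi_z$, which is a pull-back from $S_z$. ∎

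### 2.2. Monodromy and invariants

Fix $z\notin\Sigma$ and a vector $v\in\mathbf A^2$ with $\delta(z,v)\ne0$. Put $\mathcal L=\mathcal L_z$. Let $W=\mathbf A^{2e}$ be the space of pairs of polynomials

$$w(\tau)=v\tau^e+w_0(\tau),\qquad\deg w_0<e.$$

On a dense open $W^\circ$, the pair $w$ is a morphism of degree $e$ unramified over the singular points of $\mathcal L$. There, pull-back gives an orthogonal decomposition

$$H^1(\mathbf P^1,w^*\mathcal L)=H^1(\mathbf P^1,\mathcal L)\oplus\mathcal V_w.$$

The sheaf $\mathcal V$ is lisse and pure of weight $2$. Its rank is $(ce-4)-(c-4)=c(e-1)$.

**Lemma 2.3** (cf. [Ka]). *The geometric monodromy group of $\mathcal V$ is the full orthogonal group.*

*Proof.* Let $\mathbf F_Q$ be a finite field over which the data are defined. Let $a$ be the trace function of $\mathcal L$, viewed on $\mathbf F_Q^2$ with $a(0)=0$, and let $\bar a$ be its mean. The trace formula gives

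$$Q^{-1}\operatorname{Tr}(F_Q,\mathcal V_w)=-Q^{-1}\sum_{\tau\in\mathbf F_Q}\bigl(a(w(\tau))-\bar a\bigr)+O(Q^{-1/2}).$$

As $w$ ranges over $W(\mathbf F_Q)$, any eight of the variables $Q^{-1/2}(a(w(\tau))-\bar a)$ are independent, since $e\ge8$. They are bounded and centred. Their variance tends to $1$, because $\mathcal L$ is geometrically irreducible. So the eighth moment of the normalized sum tends to the Gaussian value $105$.

By [De], the monodromy group is reductive and its invariants in $\mathcal V^{\otimes8}$ have dimension at most $105$. This is the value for $O(\mathcal V)$. A reductive subgroup of $O(n)$, $n\ge5$, with the same eighth moment as $O(n)$ contains $SO(n)$ [GT, Theorem 1.4].

It remains to find an element of determinant $-1$. Choose the coordinates $w=(g,h)$ so that $g=0$ is a multiplicative point. Take $g=(\tau^2-\eta)g_1$, with $g_1$ and $h$ general, and let $\eta\to0$. The only vanishing cycles are at $\tau=0$.

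Near the multiplicative point, $\mathcal L$ has a constant subsheaf whose quotient is $\Lambda(-1)$ extended by zero. The vanishing cycles are therefore the functions on $\{\pm\sqrt\eta\}$ modulo constants. The inertia group acts on this line by the quadratic character, and trivially on the cohomology of the special fibre. ∎

**Lemma 2.4.** *Let a group $\Gamma$ act on a finite-dimensional space $\Phi$. Suppose that it preserves a subspace $\mathcal V$ with a non-degenerate quadratic form, has dense image in $O(\mathcal V)$, and acts unipotently on $\Phi/\mathcal V$. Let $\Phi'\subset\Phi$ be a subspace such that $\Phi'+\mathcal V=\Phi$ and $\Phi'\cap\mathcal V$ contains an anisotropic vector. Then a $\Gamma$-invariant linear form on $T_{a,b}(\Phi)$ vanishing on $T_{a,b}(\Phi')$ is zero.*

*Proof.* Suppose first that $\Phi=\mathcal V$. The form is then an equivariant homogeneous polynomial map $u\colon\mathcal V\to\wedge^b\mathcal V^\vee$. Let $y\in\Phi'$ be anisotropic. The value $u(y)$ is invariant under $O(y^\perp)$. It is thus a scalar if $b=0$, a multiple of $\langle y,\cdot\rangle$ if $b=1$, and zero if $b\ge2$. In each case, vanishing on $\wedge^b\Phi'$ forces $u(y)=0$. The orbit of the line through $y$ is dense, so $u=0$.

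In general, $\mathcal V$ defines a filtration of $T_{a,b}(\Phi)$ with graded pieces $T_{a',b'}(\mathcal V)\otimes T_{a-a',b-b'}(\Phi/\mathcal V)$. Refine it so that $\Gamma$ acts trivially on the second factors. The graded pieces of $T_{a,b}(\Phi')$ are the same, with $\Phi'\cap\mathcal V$ in place of $\mathcal V$ in the first factor. The assertion follows from the first case by induction on the filtration. ∎

### 2.3. Local vanishing at a multiple base point

**Proposition 2.5.** *Let $z\notin\Sigma$, and let $f=(t-z)^ef_1$ be a closed point of $V_N^\circ$ with $\delta(f_1)(z)\ne0$. Then for all $a,b\ge0$,*

$$H^{2\dim S}_{\{f\}}\bigl(S,\,T_{a,b}(\Phi_z)\otimes\mathcal J_z\bigr)=0.$$

*Proof.* Put $\mathcal G=T_{a,b}(\Phi_z)$. By local duality, we must show that $\operatorname{Hom}(\mathcal G\otimes\mathcal J_z,\Lambda)=0$. A sheaf supported in codimension $\ge k$ has no $\operatorname{Ext}^i$ to $\Lambda$ for $i<2k$. Hence this group injects into $\operatorname{Hom}(\mathcal G,\Lambda)$.

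Let $u\colon\mathcal G\to\Lambda$ be in the image, and let $i$ be the inclusion of $R_z$. The composite $\mathcal G\otimes i_*Ri^!\Lambda\to\mathcal G\to\Lambda$ is zero. Its adjoint is $i^*u\otimes{\rm id}_{Ri^!\Lambda}$. By purity, $u$ vanishes at the generic points of $R_z$.

Let $\Phi$ be the geometric generic stalk of $\Phi_z$. It suffices to show that $u$ vanishes on $T_{a,b}(\Phi)$. We shall apply Lemma 2.4.

We first construct $\Gamma$ and $\mathcal V$. Take $v=f_1(z)$ in Section 2.2. Let $O$ be the henselization of $\mathbf A^1_\eta\times W$ at the generic point of $\eta=0$. The pair

$$f+\eta^ew_0\bigl((t-z)/\eta\bigr)$$

defines a local morphism $\operatorname{Spec}O\to S$. Blow up $C\times\operatorname{Spec}O$ at the point $z$ of the closed fibre, and put $\tau=(t-z)/\eta$. Near the exceptional line, the pair defines a morphism to $\mathbf P^1$, whose restriction to that line is the generic $w$.

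The zeros of $\delta(z,w(\tau))$ are simple. So the nearby cycles on the exceptional line are $w^*\mathcal L$ away from the node. At the node the sheaf is lisse, and there is one further term $\mathcal L_v(-1)$ in degree $1$. Simplicity of the zeros also shows that $\Phi_z$ is locally constant at the image of the generic point of $\operatorname{Spec}O$, so its stalk there is identified with $\Phi$. Base change gives an exact sequence

$$0\to H^1(\mathbf P^1,w^*\mathcal L)\to\Phi\to\mathcal L_v(-1).$$

Let $\Gamma$ be the absolute Galois group of the fraction field of $O$. It fixes $u$. By Lemma 2.3, it has dense image in the orthogonal group of $\mathcal V=\mathcal V_w\subset\Phi$. It acts unipotently on $\Phi/\mathcal V$, which has dimension at most $c-2$. In particular $\dim\Phi\le ce$.

We next construct $\Phi'$. Let $G$ be the generic monic polynomial of degree $e$ specializing to $(t-z)^e$, with roots $z_1,\dots,z_e$. Let $S^\flat$ be the strict localization of $S$ at $Gf_1$, and let $\xi$ be a geometric generic point of $S^\flat$. We identify $\Phi$ with $\Phi_{z,\xi}$.

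Apply (2.1) on $S^\flat$. It gives a surjection $\mathcal H_\xi\to\bigoplus_l\Phi_{z_l,\xi}$. The duals $U_l=\Phi_{z_l,\xi}^\vee$ are therefore linearly independent subspaces of $\mathcal H_\xi^\vee$.

The variety of pairs $(z',f')$ with $f'(z')=0$ is smooth and irreducible. Let $\xi_l$ be the point of $S^\flat$ given by the generic point of its strict localization at $(z_l,Gf_1)$. It lies over a generic point of $R_z$. By Lemma 1.4.1, the only critical point of $\xi_l$ is its base point, and this specializes to $z_l$. So all the other summands of (2.1) on $S^\flat$ are locally constant at $\xi_l$. Hence the annihilator of $\mathcal H_{\xi_l}$ in $\mathcal H_\xi^\vee$ is contained in $U_l$.

Let $\Phi'_l\subset\Phi$ be the image of $\Phi_{z,\xi_l}$. Since $\Phi$ is a quotient of $\mathcal H_\xi$, the annihilators of $\Phi'_1,\dots,\Phi'_e$ in $\Phi^\vee$ are linearly independent. At most $c-2$ of them meet the annihilator of $\mathcal V$ non-trivially. At least $e/2$ others remain, and one of these has dimension at most $2c$.

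Let $\Phi'$ be the corresponding $\Phi'_l$. Then $\Phi'+\mathcal V=\Phi$. The subspace $\Phi'\cap\mathcal V$ has codimension at most $2c<\frac12\dim\mathcal V$ in $\mathcal V$, so it is not totally isotropic. The form $u$ vanishes on $T_{a,b}(\Phi')$, because it vanishes at $\xi_l$. Lemma 2.4 gives $u=0$. ∎

## 3. Cohomology of the space of quasi-maps

In this section $n=2N+1=\dim P_N$ and $m=a+b\ge1$.

### 3.1. Vanishing in high degrees

**Lemma 3.1.** *There is $\varepsilon_0>0$, depending only on $d$, with the following property. For $N$ large and $s=\lfloor\varepsilon_0N\rfloor$, there is a linear subspace $\Pi\subset P_N^\circ$ of dimension $s$, over $\overline{\mathbf F}_q$, such that every closed point of $\Pi$ satisfies (2.2) and satisfies the hypothesis of Proposition 2.5 at $s$ or more points $z$.*

*Proof.* Choose distinct finite points $z_1,\dots,z_{2s}\notin\Sigma$. Put

$$G=\prod_i(t-z_i)^e,\qquad N'=N-2es,\qquad M=48d(s+1+\#\Sigma).$$

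For $\varepsilon_0$ small we have $N'\ge2M$. Consider three conditions on $f_1\in P_{N'}$:

- (a) $f_1\in P_{N'}^\circ$;
- (b) $\delta(f_1)$ vanishes at no more than $s$ of the $z_i$;
- (c) $\sum_{z\ \rm critical}\operatorname{ord}_z\delta(f_1)<M$.

We show that each fails only in codimension greater than $s$. This is clear for (a). It holds for (b) because the values at $s+1$ points are independent.

If (a) holds and (c) fails, there are distinct points $y_l$ and integers $1\le m_l\le\operatorname{ord}_{y_l}\delta(f_1)$ with sum $M$ or $M+1$, such that $m_l\ge2$ when $y_l\notin\Sigma$. The corresponding jets are independent. We apply Lemma 1.4.1, subtracting $1$ for the position of each $y_l\notin\Sigma$. Such a point contributes at least $m_l/48d$ to the codimension. A point of $\Sigma$ contributes at least $m_l/48d-1$. The total is at least $s+1$.

A general linear subspace $\Pi'\subset P_{N'}$ of dimension $s$ therefore satisfies (a)–(c) everywhere. Put $\Pi=G\Pi'$. Condition (b) supplies the $s$ points. By (c), the sum in (2.2) is at most $12d\bigl(M+2s(1+12de)\bigr)=O_d(s)$. So (2.2) holds if $\varepsilon_0$ is small. ∎

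**Theorem 3.2.** *For $N$ large and $s=\lfloor\varepsilon_0N\rfloor$, and for all $a,b$, we have*

$$H^i\bigl(P_N,T_{a,b}(\mathcal H)\otimes\mathcal J\bigr)=0\qquad\text{for }i>2n-s.$$

*Proof.* Put $\mathcal C=T_{a,b}(\mathcal H)\otimes\mathcal J$. Let $f$ be a closed point of $\Pi$, lifted to $V_N$. By (2.1) and Proposition 2.2, $\mathcal C|_S$ is a successive extension of complexes

$$\bigotimes_z\bigl(T_{a_z,b_z}(\Phi_z)\otimes\mathcal J_z\bigr).$$

Each of these is the smooth pull-back of an external product of complexes on the $S_z$.

The local cohomology of a sheaf vanishes above twice the dimension of its support. So the costalk of each factor lies in degrees $\le2\dim S_z$. For at least $s$ factors it lies in degrees $\le2\dim S_z-1$, by Proposition 2.5. By the Künneth formula, the costalk of $\mathcal C$ on $P_N$ at $f$ lies in degrees $\le2n-s$.

Thus the restriction to $\Pi$ of the Verdier dual of $\mathcal C$ lies in degrees $\ge s-2n$. Since $\Pi$ is proper, duality gives $H^i_\Pi(P_N,\mathcal C)=0$ for $i>2n-s$.

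The $k$-th cohomology sheaf of $\mathcal C$ has support of dimension $\le n-k$. By Artin's theorem, $\mathcal C$ has no cohomology above degree $n$ on an affine open set. The complement of $\Pi$ is covered by $n-s$ affine open sets, so $H^i(P_N\setminus\Pi,\mathcal C)=0$ for $i\ge2n-s$. The localization sequence completes the proof. ∎

### 3.2. Weights and Betti numbers

The sheaf $R^kj_*\Lambda$ has weight $2k$, so Theorem 3.2 does not by itself bound the weights. We need a second estimate for

$$\mathbf H^{i,k}=H^i\bigl(P_N,T_{a,b}(\mathcal H)\otimes R^kj_*\Lambda\bigr)=H^i_c\bigl({\rm Conf}_k\times P^\circ_{N-k},\,{\rm sgn}\otimes\nu_k^*T_{a,b}(\mathcal H)\bigr)(-k).$$

**Lemma 3.3.** *The weights of $\mathbf H^{i,k}$ are at most $2m+\min(i+2k,\ 2n-k+2)$.*

*Proof.* The first bound is Deligne's. For the second, project to $P^\circ_{N-k}$, which has dimension $n-2k$. It suffices to show, for each closed point $f$, that $H^*_c({\rm Conf}_k,{\rm sgn}\otimes T_{a,b}(\mathcal H_{Gf}))$ has weights $\le2m+k+2$.

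Filter by (1.2), and expand the symmetric and exterior powers of the direct sum. Group the terms by the divisor $G_1\le G$ consisting of the points $z$ at which $\mathcal E_{f,z}$ occurs in positive degree. The graded pieces are then direct images from the spaces of decompositions $G=G_0+G_1$, with degrees $k_0,k_1$. On such a space the sheaf is ${\rm sgn}(G_0)$ tensored with a sheaf depending only on $G_1$. The latter has weights $\le2m-k_1$, since $\mathcal E$ has weights $\le1$.

For fixed $G_1$, the cohomology in $G_0$ is the sign part of $R\Gamma_c(C\setminus G_1,\Lambda)^{\otimes k_0}$. The only class of positive weight is that of $H^2_c$, and it occurs at most once in the sign part. So this step adds at most $2$ to the weights. The cohomology in $G_1$ adds at most $2k_1$. The total is at most $2m+k_1+2$. ∎

**Lemma 3.4.** *We have $\sum_{i,k}\dim\mathbf H^{i,k}\le\exp(O_d(N+m))$.*

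*Proof.* We use the following bound of Wan and Zhang [WZ, §1.1]. A closed subset of $\mathbf A^l$ defined by equations of degree $\le d'$ has total compactly supported Betti number less than $3(24d'+12)^l$.

By the Künneth formula, $T_{a,b}(\mathcal H)[-m]$ is the direct image of a sheaf $\mathcal G$ on $\operatorname{Sym}^aC\times\operatorname{Sym}^bC\times P_N^\circ$. This sheaf is an isotypic part of the direct image of $\mathcal E^{\boxtimes m}$. We must therefore bound the cohomology of ${\rm sgn}\otimes\mathcal G$ on

$$\operatorname{Sym}^aC\times\operatorname{Sym}^bC\times{\rm Conf}_k\times P^\circ_{N-k}.$$

Write $f=G'f_1$ in the last factor. Stratify by $\deg G'$, by the position of the first non-zero coefficient of $f_1$, by the multiplicities of all the divisors at $\infty$, and by the multiplicity types of the first two divisors. There are $\exp(O(N+m))$ strata, with an absolute implied constant.

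On a stratum, up to a universal homeomorphism, the finite part of each of the first two divisors is $\prod_\mu P_\mu^\mu$, with the $P_\mu$ monic, squarefree and pairwise coprime. Put $\mathcal E(P)=\bigotimes_{P(z)=0}\mathcal E_z$. Then $\mathcal G$ is a direct summand of a tensor product of the $\mathcal E(P_\mu)^{\otimes\mu}$, at most $m$ copies of $\mathcal E_\infty$, and some of the ${\rm sgn}(P_\mu)$.

By (1.1), $\mathcal E(P)\otimes{\rm sgn}(P)$ is a shifted summand of $R\pi_!\Lambda$ for the scheme of solutions of the Weierstrass equation modulo $P$. Similarly, ${\rm sgn}(P)$ is such a summand for $xy\equiv1\bmod P$. So the cohomology of a stratum is a shifted summand of the cohomology, with constant coefficients, of a fibre product of these schemes.

It remains to count variables. Introduce the products $Q_\mu=P_\mu P_{\mu+1}\cdots$, whose degrees add up to at most $m$. Impose the squarefreeness of $Q_1$ and of the divisor in ${\rm Conf}_k$, and the coprimality of the pair $f_1$, by Bézout identities with uniquely determined cofactors. Reduce the Weierstrass coefficients modulo $Q_1$, and then successively from $Q_\mu$ to $Q_{\mu+1}$ and $P_\mu$, taking quotients and remainders as variables. Each equation modulo $P_\mu$ requires $O(\deg P_\mu)$ further variables.

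Altogether we obtain a closed subset of an affine space of dimension $O_d(N+m)$, defined by equations of degree $O_d(1)$. The quoted bound applies. ∎

**Corollary 3.5.** *There are $\varepsilon\in(0,1)$ and $\beta>1$, depending only on $d$, such that for $N$ large and all $a,b$,*

$$\sum_{f\in P_N^\circ(\mathbf F_q)}\omega(f)\operatorname{Tr}\bigl(F,T_{a,b}(\mathcal H_f)\bigr)\ll\beta^{N+m}q^{m+2N-\varepsilon N}.$$

*Proof.* The sum is the alternating trace of $F$ on the cohomology in Theorem 3.2. That cohomology is built from subquotients of the $\mathbf H^{i,k}$ with $i+k\le2n-s$. Averaging the two bounds of Lemma 3.3 shows that its weights are at most $2m+2n-s/2+1$. Its dimension is bounded by Lemma 3.4. ∎

## 4. Zeros and ranks

### 4.1. Power sums of the zeros

The height of $f\in\mathbf P^1(K)$ is its degree. For $\deg f>12d$, write

$$L(E_f,s)=\prod_l\bigl(1-q^{1-s}\exp(i\theta_l)\bigr),\qquad\operatorname{tr}_m(f)=\sum_l\exp(im\theta_l).$$

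The analytic rank $r_{\rm an}(E_f)$ is the number of $\theta_l$ equal to $0$ modulo $2\pi$. The $L$-function is the characteristic polynomial of $F$ on $H^1$ of the middle extension of $\mathcal E_f$. This space is a quotient of $\mathcal H_{Gf}$ by a subspace of weights $\le1$. Since $\dim\mathcal H_{Gf}\le b_N$ for $Gf\in P_N$, by Lemma 1.4, we get

$$q^{-m}\operatorname{Tr}(F^m,\mathcal H_{Gf})=\operatorname{tr}_m(f)+O(Nq^{-m/2}).\tag{4.1}$$

There are $q^{2N+1}+1$ points of height $\le N$. The mean $\langle\ \rangle_N$ is taken over those of height greater than $12d$. Put

$$\mu_m=\sum_i\gamma_i^m+\frac{1+(-1)^m}2.$$

**Lemma 4.1.** *For $N$ large and $1\le m\le N/2$, we have $\langle\operatorname{tr}_m\rangle_N=\mu_m+O(q^{-m/6})$.*

*Proof.* Let $P$ be a closed point of $C$ of degree $\nu$, and let $\alpha\in\mathbf P^1(\mathbf F_{q^\nu})$. Consider the pairs of forms of degree $l$ whose reduction at $P$ is non-zero and represents $\alpha$. Their number is independent of $\alpha$ for $l\ge\nu-1$, and is at most $q^{2l+2}$ in any case. Dividing its generating series by $(q-1)(1-u^\nu)/((1-u)(1-qu))$ removes the common factors. It follows that the proportion of $f$ of height $\le N$ reducing to $\alpha$ is

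$$(q^\nu+1)^{-1}+O(q^{2\nu-2N}).\tag{4.2}$$

By the trace formula, $\operatorname{tr}_m(f)$ is $-q^{-m}$ times a sum over $z\in C(\mathbf F_{q^m})$ of terms of size $O(q^{m/2})$. The term at $z$ is $\operatorname{Tr}(F^m,\mathcal E_{(z,f(z))})$ unless $(z,f(z))\in D$. By (4.2), the mean number of these exceptional $z$ is $O(m)$. The error in (4.2) contributes $O(q^{7m/2-2N})=O(q^{-m/2})$. Up to $O(mq^{-m/2})$, we may therefore use the stalks of $\mathcal E$ and treat $f(z)$ as uniformly distributed over the residue field of $z$.

The points $z$ of degree $m$ contribute

$$-q^{-2m}\sum_{Y(\mathbf F_{q^m})}\operatorname{Tr}(F^m,\mathcal E)+O(q^{-m/2})=\sum_i\gamma_i^m+O(q^{-m/2}).$$

Here we added the fibres over points of smaller degree. The sum over such a fibre is $O(q^m)$ if $z\notin\Sigma$, and $O(q^{3m/2})$ otherwise.

Suppose that $m$ is even and $z\notin\Sigma$ has degree $m/2$. Put $Q=q^{m/2}$. At a smooth fibre with trace $a$ over $\mathbf F_Q$, the term is $a^2-2Q$. Its mean is $-Q+O(Q^{1/2})$, by the irreducibility of $\mathcal L_z$. So these points contribute $1+O(q^{-m/4})$. The points of degree $\le m/3$ contribute $O(q^{-m/6})$. ∎

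**Theorem 4.2.** *There are $\varepsilon>0$ and $\beta_1>1$, depending only on $d$, such that for $N$ large and all $m\ge1$,*

$$\langle\operatorname{tr}_m\rangle_N=\mu_m+O\bigl(q^{-m/6}+\beta_1^mq^{-\varepsilon N}\bigr).\tag{4.3}$$

*Proof.* By Lemma 4.1 we may assume $N<2m$. Put $B_N=\sum_{12d<\deg f\le N}\operatorname{tr}_m(f)$. Newton's identity reads

$$\operatorname{Tr}(F^m,\mathcal H_f)=\sum_{a+b=m}(-1)^b\,a\,\operatorname{Tr}\bigl(F,T_{a,b}(\mathcal H_f)\bigr).$$

So Corollary 3.5 bounds $\sum_f\omega(f)\operatorname{Tr}(F^m,\mathcal H_f)$.

We now evaluate this sum by (4.1). The weight $\omega(Gf_1)$ depends only on $G$, and

$$\sum_G\omega(G)u^{\deg G}=\prod_P\frac{1-(qu)^{\deg P}}{1-u^{\deg P}}=\frac{1-q^2u}{1-u}.$$

Hence $\sum\omega(G)\operatorname{tr}_m(f_1)=B_N-q^2B_{N-1}$, the sum being over $Gf_1\in P_N^\circ(\mathbf F_q)$. Also $|\omega(G)|\le q^{\deg G}$, so $\sum_f|\omega(f)|\ll Nq^{2N}$. We obtain

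$$\frac{B_N}{q^{2N+1}}-\frac{B_{N-1}}{q^{2N-1}}\ll m^2\beta^{N+m}q^{-\varepsilon N}+N^2q^{-m/2}.$$

Sum this estimate over the degrees $N+1,\dots,2m$, and apply Lemma 4.1 in degree $2m$. The total error is $O(m^3\beta^{3m}q^{-\varepsilon N}+q^{-m/6})$, which gives (4.3). ∎

### 4.2. The distribution of the rank

**Lemma 4.3.**

1. *For regular $f$ of large height, $r_{\rm an}(E_f)\ge\rho$. Moreover $\rho=O_d(1)$.*
2. *For $N$ large, the non-regular $f$ form a proportion $O_d(1/q)$ of the points of height $\le N$.*
3. *If $q$ is large in terms of $d$ and $N$ is large, the regular $f$ with $r_{\rm an}(E_f)$ of a given parity form a proportion $\frac12+O_d(1/q)$.*

*Proof.* 1. Off the base points, the evaluation map from $C\times P_N$ to $Y$ is a bundle of affine spaces of dimension $2N$. For $N\ge12d+2$, it follows that

$$H^{4N+2}(P_N,\mathcal H)=H^{4N+3}(C\times P_N,\mathcal E)=H^3(Y,\mathcal E)(-2N).$$

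The sheaf $\mathcal H$ is lisse on the regular locus, and its geometric coinvariants there are thus $H^3(Y,\mathcal E)(1)$. So this space is a quotient of $\mathcal H_f$ for every regular $f$, and $q$ is an eigenvalue of multiplicity at least $\rho$. Taking $N=12d+2$ gives $\rho\le b_{12d+2}$.

2. Poonen [Po, Theorem 3.4] proves that a polynomial over $\mathbf F_q[t]$ in several variables, squarefree over $K$, takes squarefree values with density equal to the product of the local densities. We apply this to $\delta(g,h)$.

The probability of a multiple zero at $P$ is $O_d(q^{-2\deg P})$ for $P\notin\Sigma$, as in Lemma 1.4.1, and $O_d(q^{-1})$ for $P\in\Sigma$. These probabilities have sum $O_d(1/q)$. The conditions at $\infty$ and at $\Xi$ exclude a further proportion $O_d(1/q)$.

3. If $f\in P_N^\circ$ has a base divisor of degree $k>0$, then (1.2) gives $\dim\mathcal H_f\le b_{N-k}+2k<b_N$. So $\wedge^{b_N}\mathcal H_f=0$. Corollary 3.5 with $(a,b)=(0,b_N)$ now gives, for $q$ large in terms of $d$,

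$$\sum_{\deg f=N}\operatorname{Tr}\bigl(F/q,\wedge^{b_N}\mathcal H_f\bigr)=o(q^{2N}),$$

where $F/q$ acts through its action on $\mathcal H_f$. Each term has absolute value at most $1$. For regular $f$, the operator $F/q$ is orthogonal, so the term is $(-1)^{b_N+r_{\rm an}(E_f)}$. The assertion follows from part 2. ∎

Put $\kappa_d=\varepsilon/(2\log\beta_1)$. For $m\le\kappa_dN\log q$, the last error term of (4.3) is at most $q^{-\varepsilon N/2}$.

**Corollary 4.4.** *Suppose that $q$ is large in terms of $d$. Let $\ell_N$ be the mean degree of $L(E_f,s)$ in $q^{-s}$. Let $\phi$ be an even Schwartz function whose Fourier transform is supported in $[-\sigma,\sigma]$, where $\sigma\le(\kappa_d/13d)\log q$. Then*

$$\lim_{N\to\infty}\Bigl\langle\sum_l\sum_{k\in\mathbf Z}\phi\Bigl(\ell_N\Bigl(\frac{\theta_l}{2\pi}+k\Bigr)\Bigr)\Bigr\rangle_N=\hat\phi(0)+\Bigl(\rho+\frac12\Bigr)\phi(0).$$

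*Proof.* We have $\ell_N\le b_N\le13dN$ for $N$ large, and $\ell_N\to\infty$ by Lemma 4.3.2. By Poisson summation, the mean is

$$\hat\phi(0)+\frac2{\ell_N}\sum_{m\ge1}\hat\phi(m/\ell_N)\langle\operatorname{tr}_m\rangle_N.$$

Insert (4.3). Each $\gamma_i=1$ contributes $\phi(0)$ in the limit, and the even $m$ contribute $\frac12\phi(0)$. The other $\gamma_i$ contribute $0$, by partial summation. ∎

**Theorem 4.5.** *Let $E$ be an elliptic curve over $\mathbf F_q(t)(\lambda)$, with $p\ge5$, of degree at most $d$ and satisfying (M) and (S). There is a constant $c_d$, depending only on $d$, for which the following hold.*

1. *We have*

$$\limsup_{N\to\infty}\Bigl|\langle r_{\rm an}(E_f)\rangle_N-\rho-\tfrac12\Bigr|\le\frac{c_d}{\log q}.\tag{4.4}$$

2. *For $i=0,1$, we have*

$$\liminf_{N\to\infty}\bigl\langle\mathbf 1_{r_{\rm an}(E_f)=\rho+i}\bigr\rangle_N\ge\frac12-\frac{c_d}{\log q}.\tag{4.5}$$

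3. *Suppose that $r=\rho$, as is the case for a rational elliptic surface, or that $E$ is defined over $\mathbf F_q(\lambda)$. Then the $f$ with $\operatorname{rank}E_f(K)\in\{r,r+1\}$ have lower density at least $1-c_d/\log q$.*

*Proof.* Put $M=\lfloor\kappa_dN\log q\rfloor$. The Fejér kernel is non-negative and takes the value $M$ at $0$. Hence

$$r_{\rm an}(E_f)\le\frac{b_N}M+\frac2M\sum_{m=1}^{M-1}\Bigl(1-\frac mM\Bigr)\operatorname{tr}_m(f).$$

Averaging and using (4.3), we get

$$\limsup_{N\to\infty}\langle r_{\rm an}(E_f)\rangle_N\le\rho+\frac12+\frac{c}{\kappa_d\log q}.$$

For the remaining assertions we may assume that $q$ is large in terms of $d$, after enlarging $c_d$. Put $R=r_{\rm an}(E_f)-\rho$. By Lemma 4.3.1, for $f$ of large height,

$$R\ \ge\ \mathbf 1_{f\text{ regular},\ R\text{ odd}}+2\cdot\mathbf 1_{f\text{ regular},\ R\ge2}-\rho\cdot\mathbf 1_{f\text{ not regular}}.$$

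By Lemma 4.3, the first term has mean $\frac12+O_d(1/q)$ and the last has mean $O_d(1/q)$. So the regular $f$ with $R\ge2$ have upper density $O_d(1/\log q)$. Together with Lemma 4.3.3, this proves part 2. Part 2 and the bound $\rho=O_d(1)$ give the lower bound in part 1.

We prove part 3. The specialization theorem ([Si1]; see [CCH] for global function fields) gives $\operatorname{rank}E_f(K)\ge r$ for all but finitely many $f$. By part 2, it suffices to show that

$$\operatorname{rank}E_f(K)-r\le r_{\rm an}(E_f)-\rho$$

for regular $f$. The Kummer map embeds $E_f(K)\otimes\Lambda$ in $\mathcal H_f(1)^{F=1}$ [Ta]. This proves the inequality if $r=\rho$, and Lemma 1.2 covers rational surfaces.

Suppose that $E$ is defined over $\mathbf F_q(\lambda)$. Then $r$ is the rank of $E(\mathbf F_q(\lambda))$, and $\rho$ is the multiplicity of the eigenvalue $q$ on $H^1(\mathbf P^1,\mathcal E)$. A regular $f$ is a separable morphism. The trace $\mathcal H_f\to H^1(\mathbf P^1,\mathcal E)$ along $f$ is surjective, and it is compatible with the trace on points. The kernel of the trace on $E_f(K)\otimes\Lambda$ has dimension $\operatorname{rank}E_f(K)-r$. It embeds in the kernel of the cohomological trace, on which $q$ has multiplicity $r_{\rm an}(E_f)-\rho$. This gives the inequality. ∎
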